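\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title[A Metric Tangent Sequence Inequality]{A Metric Extension to the
Tangent Sequence Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each UMD space or Hadamard space $M$ there is a constant $c$ with the
following property. Let $|\cdot|$ be the length function on an abelian
group obtained by averaging the increments of a map from the group into
$M$. If $(d_k)$ is an adapted sequence in the group and $(e_k)$ is its
decoupled tangent sequence, then
\[ E\left|\sum_{k=1}^n d_k\right|^2\le c^2\,E\left|\sum_{k=1}^n e_k\right|^2 .\]
Hence every Banach space that embeds coarsely or uniformly into such an
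$M$ has the decoupling property. We deduce that no Wasserstein space over
the plane embeds coarsely or uniformly into a UMD space or a Hadamard
space, and that the same is true of a $2$-uniformly convex Banach lattice.
\end{abstract}
\maketitle

\section{Introduction}
Let $(\Sigma,\mu)$ be a finite probability space, and let
$x=(x_1,\dots,x_n)$ and $x'=(x'_1,\dots,x'_n)$ consist of independent
variables with law $\mu$. An \emph{adapted sequence} will mean a sequence
$d_k=d_k(x_1,\dots,x_k)$. In law, every sequence adapted to finite
$\sigma$-fields has this form. Its \emph{decoupled version} is
\[ e_k=d_k(x_1,\dots,x_{k-1},x'_k). \]
The two sequences are \emph{tangent}: given the past, $d_k$ and $e_k$ have
the same law. Hitczenko \cite{H} and Zinn \cite{Z} showed that tangent
real martingale difference sequences have sums with comparable $L_p$
norms for $1<p<\infty$. In particular
\begin{equation}
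\label{linear}
\left\|\sum_{k=1}^n d_k\right\|_p\le c\left\|\sum_{k=1}^n e_k\right\|_p .
\end{equation}
Kwapie\'n and Woyczy\'nski (see \cite{KW}) replaced tangency by
domination of the conditional tails. Montgomery-Smith and Shen \cite{MS}
showed that it is enough to have $E[s_k\vee|d_k|]\le E[s_k\vee|e_k|]$ for
all bounded nonnegative predictable $(s_k)$.

A second line of work asks where the sequences may take their values.
McConnell \cite{Mc} and Hitczenko proved that tangent martingales in a
Banach space are comparable exactly when the space is UMD; see \cite{BY}
for a recent version in terms of tails. The one-sided inequality holds
more widely. A normed space has the \emph{decoupling property} if
(\ref{linear}) holds with $p=2$ for all adapted sequences. Neither the
exponent nor the finiteness of $\Sigma$ matters here \cite{CV,CG}. UMD
spaces and $L_1$ have this property, and $c_0$ does not.

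In this paper we remove the linear structure. The sequences will lie in
an arbitrary abelian group $G$, and their sums will be measured through
an arbitrary map $F$ from $G$ into a metric space $(M,\rho)$. We ask only
that $F$ have \emph{bounded increments}, meaning that
$\sup_a\rho(F(a+u),F(a))<\infty$ for each $u\in G$. Fix a translation
invariant mean $\mathfrak m$ on the bounded functions on $G$ (the usual
average if $G$ is finite), and put
\[ |u|_F=\big(\mathfrak m_a\,\rho(F(a+u),F(a))^p\big)^{1/p}. \]
Then $|-u|_F=|u|_F$ and $|u+u'|_F\le|u|_F+|u'|_F$. Recall that a
\emph{Hadamard space} is a complete CAT(0) space.

\begin{thm}
\label{t main}
Let $M$ be a UMD space and $1<p<\infty$, or let $M$ be a Hadamard space
and $p=2$. There is a constant $c$, depending only on $M$ and $p$, such
that for every abelian group $G$, every $F:G\to M$ with bounded
increments, and every adapted sequence $(d_k)$ in $G$ with decoupled
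version $(e_k)$,
\begin{equation}
\label{metric}
E\left|\sum_{k=1}^n d_k\right|_F^p\le c^p\,E\left|\sum_{k=1}^n e_k\right|_F^p .
\end{equation}
For Hadamard spaces one can take $c=20$.
\end{thm}

\begin{rem}
If $G=M$ is a Banach space and $F$ is the identity, then (\ref{metric})
is (\ref{linear}). So some hypothesis on $M$ is needed.
\end{rem}

\begin{rem}
The reverse of (\ref{metric}) is false, even for martingales and Hilbert
space. There is a map $F:\mathbb R\to L_2$ with $|u|_F^2=|u|$, and a real
martingale does not control its decoupled version in $L_1$.
\end{rem}

Since $F$ is arbitrary, (\ref{metric}) obstructs very weak kinds of
embedding. For a map between metric spaces, let $\omega_+(t)$ be the
supremum of the distances between images of points at distance at most
$t$, and let $\omega_-(t)$ be the infimum over points at distance at
least $t$. The map is a \emph{coarse embedding} if $\omega_+$ is finite
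and $\omega_-(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform
embedding} if $\omega_-(t)>0$ for $t>0$ and $\omega_+(t)\to0$ as $t\to0$.

\begin{thm}
\label{t rigid}
If a normed space embeds coarsely or uniformly into a UMD space or into a
Hadamard space, then it has the decoupling property.
\end{thm}

When the target is Hilbert space, this follows from the description of
the embeddable spaces as subspaces of $L_0$ \cite{AMM,R}. That
description rests on positive definite functions, which are not available
for the other targets. The closest earlier results concern cotype. It
passes, up to an arbitrarily small loss, to spaces that embed coarsely or
uniformly into a space of nontrivial type (Mendel and Naor \cite{MN}).
The same holds for cotype $2$ and Hadamard spaces (Eskenazis, Mendel and
Naor \cite{EMN}). Our first application shows that
Theorem~\ref{t rigid} is a new obstruction.

\begin{thm}
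\label{t lattice}
For each $1<s<2$ there is a Banach space with a $1$-unconditional basis,
with modulus of convexity of power type $2$ and modulus of smoothness of
power type $s$, that has no coarse or uniform embedding into any UMD
space or any Hadamard space.
\end{thm}

\begin{rem}
This space has cotype $2$ and is superreflexive, and its unit ball is
uniformly homeomorphic to that of $\ell_2$ \cite{OS}. So neither metric
cotype, nor Kalton's property $\mathcal Q$ \cite{K}, nor expander graphs
\cite{O} can rule out such an embedding.
\end{rem}

For the second application, let $\mathcal P_q(\mathbb R^2)$ be the space
of probability measures on the plane with finite $q$th moment, with the
Wasserstein metric $\mathcal W_q$. Naor and Schechtman \cite{NS} proved
that $\mathcal P_1(\mathbb R^2)$ has no bi-Lipschitz embedding into
$L_1$, and this also excludes uniform embeddings into Hilbert space
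\cite{AKR}. Andoni, Naor and Neiman \cite{ANN} excluded far more general
targets for $\mathcal P_q(\mathbb R^3)$ with $q>1$, by showing that it
contains a snowflake of every finite metric space. Their argument covers
neither the plane nor $q=1$.

\begin{thm}
\label{t plane}
Let $1\le q<\infty$. Then $\mathcal P_q(\mathbb R^2)$ has no coarse or
uniform embedding into any UMD space or any Hadamard space. In particular
it has none into $L_p$ or into the Schatten class $S_p$ for $1<p<\infty$.
\end{thm}

\begin{rem}
We do not know whether (\ref{metric}) holds for every Banach space $M$
with the decoupling property. Nor do we decide whether
$\mathcal P_1(\mathbb R^2)$ embeds coarsely into some superreflexive
space.
\end{rem}

Theorem~\ref{t main} will be deduced from an intermediate result in which
no group appears. Let $V=\bigcup_{k=0}^{n-1}\Sigma^k$ be the tree of
possible pasts, and let $v_k=(x_1,\dots,x_{k-1})\in V$. Let
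$\gamma=(\gamma_v)_{v\in V}$ have coordinates with law $\mu$. Given an
integer $m\ge2$, let $\eta_1,\dots,\eta_n$ equal $1$ with probability
$1/m$ and $0$ otherwise. All the variables $x_k$, $\gamma_v$, $\eta_k$
are independent.

For an $M$-valued function of $\gamma$, let $A_k$ be the operation of
taking the mean in the single variable $\gamma_{v_k}$. In a Hadamard
space the mean of a random point $Z$ is the minimizer $\bar Z$ of
$z\mapsto E\rho(Z,z)^2$. Let $S_k$ be the operation of substituting $x_k$
for $\gamma_{v_k}$. Starting from $U_0=Z_0=H$, where $H:\Sigma^V\to M$,
set
\[
U_k=A_kU_{k-1},\qquad
Z_k=\begin{cases}S_kZ_{k-1}&\text{if }\eta_k=1,\\
A_kZ_{k-1}&\text{if }\eta_k=0.\end{cases}
\]

\begin{thm}
\label{t tree}
Let $M$ and $p$ be as in Theorem~\ref{t main}. There is an $m$, depending
only on $M$ and $p$, such that for all $\Sigma$, $\mu$, $n$ and $H$,
\[ \|\rho(Z_n,U_n)\|_p\le3\,\|\rho(H,U_n)\|_p .\]
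For Hadamard spaces one can take $m=2$.
\end{thm}

\section{The Tree Case}

This section proves Theorem~\ref{t tree}, first for Hadamard spaces and
then for UMD spaces. We need the variance inequality and Reshetnyak's
quadruple inequality, both of which can be found in \cite{S}.

\begin{quoted}
\label{q sturm}
Let $M$ be a Hadamard space. If $Z$ is a random point with finitely many
values and $z\in M$, then
\begin{equation}
\label{variance}
\rho(\bar Z,z)^2+E\rho(Z,\bar Z)^2\le E\rho(Z,z)^2 .
\end{equation}
For all $z,z',u,u'\in M$,
\begin{equation}
\label{quadruple}
\rho(z,u')^2+\rho(z',u)^2\le
\rho(z,u)^2+\rho(z',u')^2+2\rho(z,z')\rho(u,u').
\end{equation}
\end{quoted}

\begin{lem}
\label{l step}
If $Z$ and $U$ are random points of a Hadamard space with finitely many
values, then
\[ \tfrac12E\rho(Z,\bar U)^2+\tfrac12\rho(\bar Z,\bar U)^2
\le E\rho(Z,U)^2+7E\rho(U,\bar U)^2 .\]
\end{lem}

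\begin{proof}
Put $a^2=E\rho(Z,\bar Z)^2$ and $b^2=E\rho(U,\bar U)^2$, and let
$(Z',U')$ be an independent copy of $(Z,U)$. Then
$\|\rho(Z,Z')\|_2\le2a$ and $\|\rho(U,U')\|_2\le2b$, so
(\ref{quadruple}) gives
\[ E\rho(Z,U')^2\le E\rho(Z,U)^2+4ab .\]
By (\ref{variance}),
\[ E\rho(Z,\bar U)^2\le E\rho(Z,U')^2-b^2,\qquad
\rho(\bar Z,\bar U)^2\le E\rho(Z,\bar U)^2-a^2 .\]
It remains to note that $4ab-b^2-a^2/2\le7b^2$.
\end{proof}

\begin{pro}
Theorem~\ref{t tree} holds for Hadamard spaces, with $m=2$.
\end{pro}

\begin{proof}
Fix $x_j$ and $\eta_j$ for $j<k$, which fixes $v_k$, and fix $\gamma_v$
for $v\ne v_k$. Then $Z=Z_{k-1}$ and $U=U_{k-1}$ are functions of
$\gamma_{v_k}$, and $U_k=\bar U$. The point $Z_k$ is $Z(x_k)$ or $\bar Z$
with equal probability, and $x_k$ has the same law as $\gamma_{v_k}$.
Hence Lemma~\ref{l step} gives
\[ E\rho(Z_k,U_k)^2\le E\rho(Z_{k-1},U_{k-1})^2+7E\rho(U_{k-1},U_k)^2 .\]
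For fixed $x$ the point $U_n$ does not depend on $\gamma_{v_k}$, so by
(\ref{variance}),
\[ E\rho(U_{k-1},U_k)^2\le E\rho(U_{k-1},U_n)^2-E\rho(U_k,U_n)^2 .\]
Summing over $k$, we obtain $E\rho(Z_n,U_n)^2\le7E\rho(H,U_n)^2$.
\end{proof}

For UMD spaces we use two known facts. The first is the theorem of
McConnell and Hitczenko, and the second says that $L_p(X)$ has finite
cotype. See \cite{Mc,HNVW}.

\begin{quoted}
\label{q umd}
Let $X$ be a UMD space and $1<p<\infty$. There are constants $\beta$, $C$
and $p\le q<\infty$, depending only on $X$ and $p$, with the following
properties.
\begin{enumerate}
\item If $(d_k)$ is a martingale difference sequence in $X$ with
decoupled version $(e_k)$, then
$\beta^{-1}\|\sum e_k\|_p\le\|\sum d_k\|_p\le\beta\|\sum e_k\|_p$.
\item If $u_1,\dots,u_m\in L_p(X)$, then
$(\sum\|u_i\|_p^q)^{1/q}\le C\max_\pm\|\sum\pm u_i\|_p$.
\end{enumerate}
\end{quoted}

\begin{lem}
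\label{l select}
Let $\xi_1,\dots,\xi_n$ be independent mean zero random vectors in $X$,
independent of $(\eta_k)$. Then
$\|\sum\eta_k\xi_k\|_p\le2Cm^{-1/q}\|\sum\xi_k\|_p$.
\end{lem}

\begin{proof}
Split $\{1,\dots,n\}$ into $m$ classes, and let $u_i$ be the sum of the
$\xi_k$ over the $i$th class. Every partial sum of the $\xi_k$ is a
conditional expectation of the whole sum, so
$\|\sum\pm u_i\|_p\le2\|\sum\xi_k\|_p$. Since $p\le q$,
\[ \left(\frac1m\sum_{i=1}^m\|u_i\|_p^p\right)^{1/p}
\le\left(\frac1m\sum_{i=1}^m\|u_i\|_p^q\right)^{1/q}
\le2Cm^{-1/q}\left\|\sum_{k=1}^n\xi_k\right\|_p .\]
Now choose the class of each $k$ independently and uniformly, and average
the $p$th power of this inequality.
\end{proof}

\begin{pro}
Theorem~\ref{t tree} holds for UMD spaces.
\end{pro}

\begin{proof}
Choose $m\ge2$ with $2C\beta^2m^{-1/q}\le1/3$. For fixed $x$ the $A_k$
are commuting conditional expectations. Put $Q_k=A_1\cdots A_k$, so that
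$U_k=Q_kH$, and let
\[ \delta_k=Z_k-A_kZ_{k-1}=\eta_k(S_k-A_k)Z_{k-1},\qquad
D=\sum_{k=1}^n\delta_k .\]
For fixed $(x,\eta)$, the function $\delta_k$ does not depend on
$\gamma_{v_1},\dots,\gamma_{v_k}$. So by induction
\begin{equation}
\label{Zk}
Z_k=Q_k(H+\delta_1+\dots+\delta_k).
\end{equation}
Thus $Z_n-U_n=Q_nD$, and it is enough to prove that
$\|D\|_p\le\|H-U_n\|_p$. We do this by decoupling forwards in $x$, and
then recoupling backwards in $\gamma$.

For fixed $\gamma$, the vector $\delta_k$ is a function of
$(x_j,\eta_j)_{j\le k}$ with mean zero in $x_k$. Let $(x',\eta')$ be a
copy of $(x,\eta)$ independent of everything else, let $S'_k$ substitute
$x'_k$ for $\gamma_{v_k}$, and put $\xi_k=(S'_k-A_k)Z_{k-1}$. The
decoupled version of $(\delta_k)$ is $(\eta'_k\xi_k)$. Given
$(x,\eta,\gamma)$, the $\xi_k$ are independent with mean zero. Hence
Theorem~\ref{q umd} and Lemma~\ref{l select} give
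\begin{equation}
\label{forward}
\|D\|_p\le\beta\left\|\sum_{k=1}^n\eta'_k\xi_k\right\|_p
\le2C\beta m^{-1/q}\left\|\sum_{k=1}^n\xi_k\right\|_p .
\end{equation}

Now let $K=H+D$. By (\ref{Zk}) we have
$Q_{k-1}K=Z_{k-1}+\sum_{j\ge k}\delta_j$, and the last sum does not
depend on $\gamma_{v_k}$. Therefore
\[ \xi_k=(S'_k-A_k)Q_{k-1}K=S'_k(Q_{k-1}K-Q_kK). \]
Fix $(x,\eta)$, and fix $\gamma_v$ for $v\notin\{v_1,\dots,v_n\}$. Then
$Q_{k-1}K-Q_kK$ is a function of $\gamma_{v_n},\dots,\gamma_{v_k}$ with
mean zero in $\gamma_{v_k}$. Read in the order $k=n,\dots,1$, these
functions form a martingale difference sequence, and $(\xi_k)$ is its
decoupled version. Applying Theorem~\ref{q umd} and then integrating over
the fixed variables, we get
\begin{equation}
\label{backward}
\left\|\sum_{k=1}^n\xi_k\right\|_p\le\beta\|K-Q_nK\|_p
\le\beta\big(\|H-U_n\|_p+2\|D\|_p\big).
\end{equation}
Together (\ref{forward}) and (\ref{backward}) give
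$3\|D\|_p\le\|H-U_n\|_p+2\|D\|_p$. As $D$ takes finitely many values,
this is what we wanted.
\end{proof}

\section{The General Case}

We now pass from trees to groups. Write $f_k=\sum_{j\le k}d_j$ and
$g_k=\sum_{j\le k}e_j$, and put $f=f_n$ and $g=g_n$.

\begin{proof}[Proof of Theorem~\ref{t main}]
For a random element $u$ of $G$ with finitely many values, let
$[u]=(E|u|_F^p)^{1/p}$. This is symmetric and subadditive. Take $m$ from
Theorem~\ref{t tree}, and consider the mixed sum
\[ h=\sum_{k=1}^n\big(\eta_kd_k+(1-\eta_k)e_k\big). \]
We claim that $[h]\le9[g]$.

We may realize $x'$ as $x'_k=\gamma_{v_k}$, since given $(x,\eta)$ these
variables are independent with law $\mu$. Let $x''$ be a further
independent copy of $x$. Define $e''_k$, $g''$ and $h''$ like $e_k$, $g$
and $h$, with $x''$ in place of $x'$. For $v\in\Sigma^{k-1}$ and
$\sigma\in\Sigma$ write $d(v,\sigma)=d_k(v,\sigma)$. For each $a\in G$ we
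apply Theorem~\ref{t tree} to
\[ H(\gamma)=F\left(a+\sum_{v\in V}d(v,\gamma_v)\right). \]
Observe that $H=F(b+g)$, where
\[ b=a+\sum_{v\notin\{v_1,\dots,v_n\}}d(v,\gamma_v). \]
For both kinds of target we have $\rho(\bar Z,z)^p\le E\rho(Z,z)^p$.
Using this once for each mean that is taken, we find that for every
$z\in M$,
\begin{equation}
\label{jensen}
\begin{split}
\rho(U_n,z)^p&\le E''\rho(F(b+g''),z)^p,\\
\rho(Z_n,z)^p&\le E''\rho(F(b+h''),z)^p,
\end{split}
\end{equation}
where $E''$ is the expectation in $x''$. In particular all the distances
below are bounded functions of $a$.

Let $N(\phi)=(\mathfrak m_aE|\phi|^p)^{1/p}$, which is a seminorm. The
expectation is a finite sum, and $b-a$ does not depend on $a$. So the
invariance of $\mathfrak m$ gives
\[ N\big(\rho(F(b+u),F(b+u'))\big)=[u-u'] \]
whenever $u$ and $u'$ are among $0,g,g'',h,h''$. By
Theorem~\ref{t tree} and (\ref{jensen}),
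\begin{align*}
[h]&\le N\big(\rho(F(b+h),Z_n)\big)+3N\big(\rho(H,U_n)\big)
+N\big(\rho(U_n,F(b))\big)\\
&\le[h-h'']+3[g-g'']+[g].
\end{align*}
Clearly $[g-g'']\le2[g]$. Also $h-h''=g-\tilde g$, where
$\tilde g=\sum(\eta_ke_k+(1-\eta_k)e''_k)$ has the same law as $g$. So
$[h-h'']\le2[g]$, and the claim follows.

Finally, put each $k$ into one of $m$ classes, independently and
uniformly. Let $h^{(i)}$ be the mixed sum that uses $d_k$ on the $i$th
class and $e_k$ elsewhere. Each $h^{(i)}$ has the law of $h$, and
\[ f=\sum_{i=1}^mh^{(i)}-(m-1)g .\]
Therefore $[f]\le10m[g]$.
\end{proof}

An embedding will give us only a bound in probability. To turn it into a
moment inequality we use Burkholder's good-$\lambda$ method \cite{B}, as
adapted to decoupling in \cite{CV}, together with the following result
\cite[Lemma 1]{H}.

\begin{quoted}
\label{q max}
If $(d_k)$ is an adapted sequence in a normed space with decoupled
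version $(e_k)$, then $P(\max_k\|d_k\|>t)\le2P(\max_k\|e_k\|>t)$ for all
$t>0$.
\end{quoted}

\begin{lem}
\label{l extrapolate}
Let $Y$ be a normed space. Suppose there is an $R>0$ such that for all
adapted sequences in $Y$ and all $t>0$,
\begin{equation}
\label{weak}
\|g\|_2\le t\quad\text{implies}\quad P(\|f\|\ge Rt)\le1/8 .
\end{equation}
Then $Y$ has the decoupling property.
\end{lem}

\begin{proof}
The conditional means of the $d_k$ add up to $E[g|x]$, whose $L_2$ norm
is at most $\|g\|_2$. So after subtracting them we may assume that
$(d_k)$ is a martingale difference sequence. Given $x$, the $e_k$ are
then independent with mean zero. Hence
$\tau_k=(E[\|g_k\|^2|x])^{1/2}$ increases with $k$, and it depends only
on $x_1,\dots,x_{k-1}$. Put $f^*_k=\max_{j\le k}\|f_j\|$,
$d^*=\max_k\|d_k\|$ and $\epsilon=1/(R+1)$.

Given $\lambda>0$, let $w_k$ be the indicator of the predictable event
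\[ \{\lambda<f^*_{k-1}\le2\lambda,\ \tau_k\le\epsilon\lambda\}. \]
The decoupled version of $(w_kd_k)$ is $(w_ke_k)$, and
$E[\|\sum w_ke_k\|^2|x]\le\epsilon^2\lambda^2$. We apply (\ref{weak})
conditionally on each initial segment $(x_1,\dots,x_j)$ at which
$\|f_j\|$ first exceeds $\lambda$. This gives
\[ P\left(\left\|\sum_{k=1}^n w_kd_k\right\|\ge R\epsilon\lambda\right)
\le\tfrac18P(f_n^*>\lambda). \]
Suppose that $f_n^*>2\lambda$ and $\tau_n\vee d^*\le\epsilon\lambda$.
Then $\sum w_kd_k=f_l-f_j$, where $j$ and $l$ are the first times at
which the norm exceeds $\lambda$ and $2\lambda$. This vector has norm at
least $(1-\epsilon)\lambda=R\epsilon\lambda$. Thus
\[ P(f_n^*>2\lambda)\le\tfrac18P(f_n^*>\lambda)
+P(\tau_n\vee d^*>\epsilon\lambda). \]
Integrating against $2\lambda\,d\lambda$ yields
$\|f_n^*\|_2^2\le8\epsilon^{-2}\|\tau_n\vee d^*\|_2^2$. Finally
$\|\tau_n\|_2=\|g\|_2$, and $\|d^*\|_2\le4\sqrt2\|g\|_2$ by
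Theorem~\ref{q max} and Doob's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t rigid}]
Let $F:Y\to M$ be the embedding, and let $c$ be the constant of
Theorem~\ref{t main} for $p=2$. There are $r,R>0$ with
\[ 6c\,\omega_+(r)<\omega_-(Rr). \]
Indeed, for a coarse embedding take $r=1$ and $R$ large, and for a
uniform embedding take $r$ small and $R=1/r$. Subdividing segments shows
that $\omega_+(t)\le(1+t/r)\omega_+(r)$. So $F$ has bounded increments on
the additive group of $Y$, and
\[ \omega_-(\|u\|)\le|u|_F\le(1+\|u\|/r)\,\omega_+(r). \]
If $\|g\|_2\le r$, then (\ref{metric}) gives
\[ \omega_-(Rr)^2P(\|f\|\ge Rr)\le c^2E|g|_F^2\le4c^2\omega_+(r)^2 .\]
This proves (\ref{weak}) for $t=r$, and scaling the sequence gives it for
all $t$. Now apply Lemma~\ref{l extrapolate}.
\end{proof}

\section{The Two Examples}

One martingale will serve for both Theorem~\ref{t lattice} and
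Theorem~\ref{t plane}. That alternating two kinds of $\ell_p$-sum can
destroy martingale inequalities goes back to Bourgain \cite{Bo}, Garling
\cite{G} and Qiu \cite{Q}. Cox and Veraar \cite{CV} point out that
Garling's example does not decide whether lattices of finite cotype have
the decoupling property, so we give the construction in full.

Fix $1\le s<2$ and a positive integer $N$, and let $L=2^N$. Let
$\mathcal D$ be the family of dyadic subintervals of $\{1,\dots,L\}$ with
at least two elements, and let $J^-$ and $J^+$ be the left and right
halves of $J\in\mathcal D$. Put $\Omega=\{0,1\}^{\mathcal D}$, with
points $t=(t_J)$. For $1\le i\le L$, let $\mathcal A_i$ be the partition
of $\Omega$ generated by the coordinates $t_J$ with $\min J\le i$. Each
of these partitions refines the one before.

Let $\mathcal T_N$ be the space of real arrays $y=(y_i(B))$, where
$1\le i\le L$ and $B\in\mathcal A_i$. We also regard $y_i$ as a function
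on $\Omega$. Call a seminorm on $\mathcal T_N$ \emph{$s$-admissible} if
the following is true. Whenever $\pi$ is a probability measure on
$\Omega$ and $u,z\in\mathcal T_N$, with $\sum_iz_i^2\le1$ everywhere on
$\Omega$, the array $y_i(B)=u_i(B)\pi(B)^{1/s}$ satisfies
\begin{equation}
\label{admissible}
\frac13E_\pi\sum_{i=1}^Lu_iz_i\le\|y\|
\le2\left(E_\pi\sum_{i=1}^Lu_i^2\right)^{1/2}.
\end{equation}

\begin{pro}
\label{p example}
Let $\theta=4^{-1/s}$, so that $\theta<1/2$. There is a martingale
difference sequence in $\mathcal T_N$ such that, for every $s$-admissible
seminorm,
\[ E\|f\|\ge\frac{1-2\theta}{12}N
\qquad\text{and}\qquad\|g\|_2\le2\sqrt N .\]
\end{pro}

\begin{proof}
Let $(\varepsilon_J)_{J\in\mathcal D}$ be independent symmetric signs.
For each $J$ define a measure $\pi_J$ on $\{0,1\}$, and functions $a_J$
and $b_J$ of $t_J$, as follows.
\begin{itemize}
\item If $\varepsilon_J=1$, then $\pi_J$ is uniform,
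$a_J=\chi_{\{t_J=0\}}$ and $b_J=\chi_{\{t_J=1\}}$.
\item If $\varepsilon_J=-1$, then $\pi_J$ is the point mass at $0$,
$a_J=\sqrt\theta$ and $b_J=\sqrt{1-\theta}$.
\end{itemize}
For both values of the sign we have $a_J^2+b_J^2=1$ and
\begin{equation}
\label{blind}
a_J(t_J)\,\pi_J(t_J)^{1/s}=2^{-1/s}\chi_{\{t_J=0\}} .
\end{equation}
Let $\pi$ be the product of the $\pi_J$, and put
\[ z_i=\prod_{J:\,i\in J^-}a_J\prod_{J:\,i\in J^+}b_J,\qquad
y_i(B)=z_i(B)\pi(B)^{1/s} .\]
Then $z\in\mathcal T_N$, and $\sum_iz_i^2=1$ everywhere.

The map $J\mapsto\max J^-$ is a bijection from $\mathcal D$ onto
$\{1,\dots,L-1\}$, and we reveal the signs in this order. The formula for
$y_i$ involves only those $J$ with $\min J\le i$. By (\ref{blind}), it
does not depend on $\varepsilon_J$ when $i\in J^-$. So $y_i$ depends only
on the signs with $\max J^-<i$. It follows that
\[ d_J=\varepsilon_J\big(\chi_{J^-}(i)\,y_i\big)_{1\le i\le L} \]
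is the sign $\varepsilon_J$ times a predictable vector. The sum of the
$d_J$, and the sum of their decoupled versions, are
\[ f=(\sigma_iy_i)_i,\qquad g=(\sigma'_iy_i)_i,\qquad
\sigma_i=\sum_{J:\,i\in J^-}\varepsilon_J,\qquad
\sigma'_i=\sum_{J:\,i\in J^-}\varepsilon'_J, \]
where $(\varepsilon'_J)$ is an independent copy of the signs. Each
$\sigma'_i$ has at most $N$ terms, so the upper bound in
(\ref{admissible}) gives
\[ E\|g\|^2\le4E\sum_{i=1}^L(\sigma'_i)^2E_\pi z_i^2\le4N .\]

For the lower bound put $p_J=E_\pi\sum_{i\in J}z_i^2$. The sum
$\sum_{i\in J}z_i^2$ is a product of factors $a_I^2$ or $b_I^2$ over the
intervals $I$ that strictly contain $J$. Hence $p_J$ is independent of
$\varepsilon_J$, and $E_\pi\sum_{i\in J^-}z_i^2=p_JE_\pi a_J^2$. Also
$\sum_Jp_J=N$. By (\ref{admissible}),
\[ 3\|f\|\ge E_\pi\sum_{i=1}^L\sigma_iz_i^2
=\sum_{J\in\mathcal D}p_J\,\varepsilon_JE_\pi a_J^2 .\]
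The factor $\varepsilon_JE_\pi a_J^2$ equals $1/2$ or $-\theta$ according
to the sign $\varepsilon_J$. So the right side has expectation
$(1-2\theta)N/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t lattice}]
For $y\in\mathcal T_N$ put $n_L(B)=|y_L(B)|$, and for $i<L$ and
$B\in\mathcal A_i$ put
\[ n_i(B)^2=y_i(B)^2+
\Bigg(\sum_{B'\in\mathcal A_{i+1},\,B'\subset B}n_{i+1}(B')^s\Bigg)^{2/s}. \]
Let $\|y\|=(\sum_{B\in\mathcal A_1}n_1(B)^s)^{1/s}$. We check that this
norm is $s$-admissible.

If $y_i(B)=u_i(B)\pi(B)^{1/s}$, then $n_i(B)=\alpha_i(B)\pi(B)^{1/s}$,
where $\alpha_{L+1}=0$ and
\[ \alpha_i^2=u_i^2+E_\pi[\alpha_{i+1}^s|\mathcal A_i]^{2/s},\qquad
\|y\|=(E_\pi\alpha_1^s)^{1/s}. \]
Since $s\le2$, Jensen's inequality gives $\|y\|^2\le E_\pi\sum u_i^2$.
Next let $\kappa_i=(1-\sum_{j<i}z_j^2)^{1/2}$. Then
$\kappa_i^2=z_i^2+\kappa_{i+1}^2$, and $\kappa_{i+1}$ is
$\mathcal A_i$-measurable. Since $s\ge1$, the Cauchy--Schwarz inequality
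gives
\[ \kappa_i\alpha_i\ge z_iu_i+E_\pi[\kappa_{i+1}\alpha_{i+1}|\mathcal A_i]. \]
Hence $\|y\|\ge E_\pi\alpha_1\ge E_\pi\sum u_iz_i$, which proves
(\ref{admissible}).

Let $Y$ be the $\ell_2$-sum of the spaces $\mathcal T_N$ with these
norms. It is built from the real line by $\ell_s$-sums and $\ell_2$-sums.
So it has a $1$-unconditional basis, and it is $s$-convex and $2$-concave
with constants $1$. For $s>1$, such a lattice has moduli of convexity and
smoothness of power types $2$ and $s$ \cite[Theorem 1.f.1]{LT}. By
Proposition~\ref{p example} it fails the decoupling property, and
Theorem~\ref{t rigid} applies.
\end{proof}

Now let $\mathcal M$ be the space of finitely supported signed measures
on $\mathbb R^2$ of total mass zero, with the norm
\[ \|\nu\|=\sup\left\{\int\phi\,d\nu:\ \phi\text{ is $1$-Lipschitz}\right\}. \]
By the Kantorovich--Rubinstein theorem, $\|\nu\|$ is the least cost of
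moving $\nu^+$ to $\nu^-$ when cost equals distance.

\begin{lem}
\label{l plane}
There is a linear map $T:\mathcal T_N\to\mathcal M$ such that
$y\mapsto\|Ty\|$ is $1$-admissible. Consequently $\mathcal M$ fails the
decoupling property.
\end{lem}

\begin{proof}
Let $\Lambda\ge16|\Omega|\sqrt L$ be a power of $2$. Number the atoms of
$\mathcal A_i$, and let $k_i(t)\in\{1,\dots,|\Omega|\}$ be the number of
the atom containing $t$. Give $t$ the height
$h(t)=4\sum_ik_i(t)\Lambda^{-i}$. If $t$ and $t'$ lie in the same atom of
$\mathcal A_i$, then
\begin{equation}
\label{close}
|h(t)-h(t')|\le8|\Omega|\Lambda^{-i-1}\le\Lambda^{-i}/(2\sqrt L).
\end{equation}
If $\mathcal A_i$ is the first partition that separates them, then
\begin{equation}
\label{far}
|h(t)-h(t')|\ge4\Lambda^{-i}-8|\Omega|\Lambda^{-i-1}\ge2\Lambda^{-i}.
\end{equation}
Let $r_i$ be the Rademacher function on $[0,1]$ whose intervals of
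constancy have length $\Lambda^{-i}$. Define $\nu_{i,t}\in\mathcal M$ by
\[ \int\phi\,d\nu_{i,t}=\int_0^1r_i(\tau)\,\partial_\tau\phi(\tau,h(t))\,d\tau .\]
This measure is a sum of $2\Lambda^i$ signed unit masses. Choose a point
$t_B$ in each atom $B$, and put
\[ Ty=\sum_{i=1}^L\sum_{B\in\mathcal A_i}y_i(B)\,\nu_{i,t_B}. \]

Let $y_i(B)=u_i(B)\pi(B)$. If $t\in B\in\mathcal A_i$, then
$\|\nu_{i,t}-\nu_{i,t_B}\|\le L^{-1/2}$ by (\ref{close}). Moreover, for
each $t$,
\[ \left\|\sum_{i=1}^Lu_i(t)\nu_{i,t}\right\|
\le\int_0^1\left|\sum_{i=1}^Lu_i(t)r_i(\tau)\right|d\tau
\le\left(\sum_{i=1}^Lu_i(t)^2\right)^{1/2}. \]
Averaging over $t$ with respect to $\pi$, we get
\[ \|Ty\|\le E_\pi\left(\sum_{i=1}^Lu_i^2\right)^{1/2}
+L^{-1/2}E_\pi\sum_{i=1}^L|u_i|
\le2\left(E_\pi\sum_{i=1}^Lu_i^2\right)^{1/2}. \]

For the lower bound we use a Riesz product. Given $z$ with
$\sum z_i^2\le1$, let
\[ \psi(\tau,t)=\operatorname{Im}\prod_{j=1}^L
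\big(1+\sqrt{-1}\,z_j(t)r_j(\tau)\big),\qquad
\phi(\tau,h(t))=\int_0^\tau\psi(\tau',t)\,d\tau' .\]
By (\ref{far}) the map $h$ is injective, so $\phi$ is well defined on
$[0,1]\times h(\Omega)$. We have $|\psi|\le\sqrt e$ and
$\int_0^1r_i\psi\,d\tau=z_i(t)$.

Suppose that $\mathcal A_i$ is the first partition separating $t$ from
$t'$. On a dyadic interval of length $2\Lambda^{-i}$, the $r_j$ with
$j<i$ are constant, and the others are independent with mean zero. Since
$z_j(t)=z_j(t')$ for $j<i$, the function $\psi(\cdot,t)-\psi(\cdot,t')$
has integral zero over every such interval. Each $\tau$ is within
$\Lambda^{-i}$ of an endpoint of one of them, so by (\ref{far}),
\[ |\phi(\tau,h(t))-\phi(\tau,h(t'))|\le2\sqrt e\,\Lambda^{-i}
\le\sqrt e\,|h(t)-h(t')| .\]
Thus $\phi$ has Lipschitz constant at most $\sqrt{2e}<3$, and it extends
to the plane with the same constant. Therefore
\[ 3\|Ty\|\ge\int\phi\,d(Ty)=\sum_{i=1}^L\sum_{B\in\mathcal A_i}y_i(B)z_i(B)
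=E_\pi\sum_{i=1}^Lu_iz_i .\]
The last assertion follows from Proposition~\ref{p example}, since $N$ is
arbitrary.
\end{proof}

To reach probability measures, and exponents $q>1$, we add a heavy
background on a fine grid. This device is modelled on \cite{ANN}.

\begin{proof}[Proof of Theorem~\ref{t plane}]
We first show that for each finite $S\subset\mathcal M$ there is a map
$\iota_S:S\to\mathcal P_q(\mathbb R^2)$ with
\begin{equation}
\label{snowflake}
\tfrac12\|\nu-\nu'\|\le\mathcal W_q(\iota_S\nu,\iota_S\nu')^q\le2\|\nu-\nu'\| .
\end{equation}
Moving the atoms slightly, we may suppose that all the measures in $S$
are carried by a finite square grid $\Gamma$ of mesh $\epsilon$, at the
price of changing the distances in $S$ by at most ten percent. Let
$\nu_0$ give each point of $\Gamma$ the same mass, larger than three
times the total variation of any member of $S$.

Consider the least cost of moving $\nu_0+\nu$ to $\nu_0+\nu'$, when the
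cost is the $q$th power of the distance. It is at least
$\epsilon^{q-1}\|\nu-\nu'\|$, because distinct points of $\Gamma$ are at
least $\epsilon$ apart. It is at most
$\sqrt2\,\epsilon^{q-1}\|\nu-\nu'\|$. To see this, take an optimal plan
for $\|\nu-\nu'\|$, and replace each of its moves by simultaneous moves
of the same mass along all the edges of a shortest grid path. The
background supplies the mass that this requires. Dividing by the total
mass and dilating the plane now gives (\ref{snowflake}).

Suppose that $\Phi:\mathcal P_q(\mathbb R^2)\to M$ is a coarse or uniform
embedding, with moduli $\omega_\pm$. In both cases $\omega_+$ is finite,
because the domain is geodesic. Take an ultrafilter on the finite sets
$S\subset\mathcal M$ containing $0$ that refines the order by inclusion.
Let $\widetilde M$ be the ultralimit of the pointed spaces
$(M,\Phi(\iota_S0))$. It is a UMD space if $M$ is, and a Hadamard space
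if $M$ is. By (\ref{snowflake}), the maps $\Phi\circ\iota_S$ induce a map
$F:\mathcal M\to\widetilde M$ with
\[ \omega_-\big((\|\nu-\nu'\|/2)^{1/q}\big)\le\rho(F(\nu),F(\nu'))
\le\omega_+\big((2\|\nu-\nu'\|)^{1/q}\big). \]
So $F$ is a coarse or uniform embedding. This contradicts
Theorem~\ref{t rigid} and Lemma~\ref{l plane}.
\end{proof}

\end{document}
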